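# Semidefinite programs with sparse or low-rank constraints in $N^{2.5+o(1)}$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized interior-point method for semidefinite programs (SDPs) of order at most $N$ whose constraint matrices are combinations of $N$ given rank-one matrices. It reaches accuracy $\varepsilon$ in $N^{2.5+o(1)}$ arithmetic operations times a factor nearly linear in $\log(1/\varepsilon)$. The class includes the Max-Cut, Lovász theta and matrix completion SDPs. For Max-Cut on $n$ vertices, the best previous bound known to us is the classical $n^{\omega+1/2}$, currently $n^{2.75}$. Our method takes about $\sqrt N$ steps but needs full factorizations only about $N^{1/4}$ times, so its amortized cost per step is $N^{2+o(1)}$. We assume nothing about solution rank, strict complementarity, nondegeneracy or conditioning.

## 1. Introduction

Consider
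$$\mathrm{OPT}=\min\{\langle C,X\rangle:\ \langle A_i,X\rangle=b_i\ (1\le i\le m),\ X\succeq0\},\tag{P}$$
where the data are real symmetric $n\times n$ matrices and the $A_i$ are linearly independent. The cost $C$ may be dense. We say that (P) has *size* $N\ge n$ if the constraints are given as
$$A_i=U\operatorname{Diag}(d_i)U^\top,\qquad U\in\mathbb R^{n\times N},\quad d_i\in\mathbb R^N.\tag{1}$$
In particular $m\le N$. Examples:

- The Max-Cut SDP [GW] has $N=n$.
- Constraints given in factored low-rank form have $N\le n+\sum_i\operatorname{rank}A_i$.
- Constraints that together touch $s$ off-diagonal positions have $N\le n+s$, using the vectors $e_i$ and $e_i+e_j$.

### Previous results

Classical interior-point methods [NN, Al] take about $\sqrt n$ steps. Under (1) the Newton matrix is formed by a Hadamard product (see [BYZ]), so the total cost is $\sqrt n\,N^\omega\log(1/\varepsilon)$, up to lower-order factors.

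For general SDPs the best known bounds are:

- $\sqrt n(mn^2+m^\omega+n^\omega)$ [JKLPS];
- $\sqrt n(m^2+n^4)+m^\omega+n^{2\omega}$ [HJSTZ];
- $n^\omega+n^2m^{3/2}$ when $m\le n$ [SZ];
- $m(\mathrm{nnz}+m^2+n^\omega)$, by cutting planes [LSW].

Rank-one structure is exploited in [JNW] to improve the classical bound when $N\gg n$. None of these bounds beats $n^{\omega+1/2}$ when $m$ and $N$ are $\Theta(n)$. Indeed, [JKLPS] describe the inversion of the slack matrix and Hessian at every step as natural barriers to further improvement. For linear programs this barrier was removed in [CLS].

Chiu and Zhang [CZ], our starting point, ask how cheap a high-accuracy interior-point step can be. They split the Newton system into a low-rank part and a well-conditioned part and obtain $O(n^3)$ per step. Their analysis needs a unique low-rank solution, strict complementarity and an injectivity condition, and the constants depend on the associated condition numbers. We show that a suitable barrier forces a splitting of this kind on every instance, relative to a factorization computed many steps earlier.

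### The result

We count real arithmetic operations. As in [JKLPS], a $d\times d$ symmetric eigendecomposition is charged $d^{\omega+o(1)}$. Let $\mathrm{MM}(N,k)$ be the cost of a matrix product with dimensions $N,N,k$ in any order. The notation $O^*$ hides factors $N^{o(1)}$ and powers of $\log\log(1/\varepsilon)$.

**Theorem 1.** Suppose (P) has size $N$ and has an optimal solution whose trace is at most a given $\tau$. Let $0<\varepsilon<1/2$ and $1\le L\le\sqrt n$. There is a randomized algorithm that, with high probability, returns $X\succeq0$ with
$$\langle C,X\rangle\le \mathrm{OPT}+\varepsilon\tau\|C\|,\qquad|\langle A_i,X\rangle-b_i|\le\varepsilon\tau\|A_i\|\quad(1\le i\le m),$$
in time
$$O^*\!\left(\sqrt n\left[\frac{N^\omega}{L}+\mathrm{MM}\!\left(N,\frac{L^2N}{n}\right)\right]\log\frac1\varepsilon\right).$$

**Corollary 2.** The same guarantee can be achieved in time $O^*(N^{2.5}\log(1/\varepsilon))$.

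*Proof.* Pad the data with zeros so that $n=N$, and take $L=N^{1/4}$. Use $\omega\le9/4$ [OAI] and $\mathrm{MM}(N,\sqrt N)=N^{2+o(1)}$ [Uz, ABZ]. ∎

For Max-Cut, run the algorithm with $\varepsilon/n^{O(1)}$ and rescale the diagonal to $1$. This gives an exactly feasible solution within relative error $\varepsilon$ of the SDP optimum.

The improvement does not depend on the recent matrix multiplication bounds. For $n=N$ the exponents are:

| Multiplication algorithm | $L$ | Previous | Theorem 1 |
|---|---|---|---|
| Schoolbook | $N^{1/3}$ | $3.5$ | $3.167$ |
| Laser method [ADV+] | $N^{0.29}$ | $2.872$ | $2.583$ |
| [OAI, Uz] | $N^{1/4}$ | $2.75$ | $2.5$ |

We do not improve the bounds for dense, full-rank constraints, and we do not analyze bit complexity. Under its assumptions, [CZ] remains faster when $N$ is close to $n^2$.

### The idea

With the logarithmic barrier, a rank-one change of the slack can change the whole Hessian. For example, take $A_j=e_1e_j^\top+e_je_1^\top$ for $j\ge2$ and slack $S=I$. Doubling $S_{11}$ halves the Hessian. Our proof has three parts.

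1. We construct a barrier that satisfies two *leverage inequalities* (Section 3). One prevents the Hessian from growing in many directions. The other prevents it from shrinking in many directions.
2. We freeze the weights of this barrier to get a local model that is good for about $L$ steps (Section 4). Throughout those steps, the preconditioned Hessian has only about $L^2N/n$ outlying eigenvalues. The same number of random probes suffices to estimate the gradient.
3. We show that polylogarithmically many model minimizations recenter the true barrier (Section 5).

The barrier is of Lee–Sidford type [LS]. Song and Zhang [SZ] recently constructed a matrix Lee–Sidford barrier, also as a minimum over $m\times m$ matrices and also analyzed along exponential curves, in order to reduce the iteration count when $m\ll n$. Ours has two further matrix variables, which produce the second leverage inequality. They were suggested by Lehner's formula for norms of free operators [Le].

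The gradient estimator combines a control variate with the deflation idea of Hutch++ [MMMW]. Occasional exact computation mixed with cheap estimates was used for low-accuracy Max-Cut in [LP]. Section 5 is in the spirit of relative smoothness [LFN].

## 2. Conventions and tools

Let $q=\lceil C_0\log(N+1+\log(1/\varepsilon))\rceil$ for a large constant $C_0$. The notation $\tilde O$ hides powers of $q$, and "poly" means $e^{O(q)}$. An error is *negligible* if it can be made $e^{-Cq}$, for any constant $C$, at the cost of an $\tilde O(1)$ factor in time. Each random step fails with probability $O(e^{-q})$, so a union bound covers the whole run. The norm $\|\cdot\|$ is the operator norm.

For symmetric $K\in\mathbb R^{m\times m}$ and symmetric $Y,Y'\in\mathbb R^{n\times n}$, put
$$\Phi_K(Y)=\sum_{i,j}K_{ij}A_iYA_j,\qquad Q(Y,Y')_{ij}=\operatorname{tr}(A_iYA_jY').$$
On positive semidefinite arguments, both are positive semidefinite and monotone in each argument. Also $\langle Y',\Phi_K(Y)\rangle=\langle Y,\Phi_K(Y')\rangle$. With $D=[d_1\cdots d_m]$,
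$$\Phi_K(Y)=U\big[(DKD^\top)\circ(U^\top YU)\big]U^\top,\qquad Q(Y,Y')=D^\top\big[(U^\top YU)\circ(U^\top Y'U)\big]D.\tag{2}$$
So both cost $O^*(N^\omega)$. Congruences and changes of basis in $\operatorname{span}(A_i)$ preserve the form (1), and cost the same.

We use the scalar functions
$$\ell(x)=x-\log(1+x),\qquad u(x)=x+\frac{(1+x)^{-q}-1}{q},\qquad\gamma_\lambda(x)=\frac{x^2}{\lambda+x}.$$
The first two are $+\infty$ for $x\le-1$, and the third is $+\infty$ for $x\le-\lambda$. For $0<\eta<1$ and $\lambda=3+2\log(1+\eta^{-2})$,
$$(1-\eta)\gamma_\lambda\le\ell\le\gamma_1\le u\le\gamma_{1/q}.\tag{3}$$
The last three inequalities follow from $\log(1+x)\ge x/(1+x)$ and Bernoulli's inequality. For the first, there are three cases.

- If $-1<x\le0$, then $\ell(x)\ge x^2/2\ge\gamma_\lambda(x)$.
- If $0<x\le\eta^{-2}$, then $\ell(x)\ge x^2/(2+2x)$ gives $\frac1{\log(1+x)}-\frac1x\ge\frac1{2+2\log(1+x)}\ge\frac1\lambda$. This rearranges to $\ell(x)\ge\gamma_\lambda(x)$.
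- If $x>\eta^{-2}$, then $\log(1+x)\le\sqrt x\le\eta x$, and $\gamma_\lambda(x)\le x$.

We use three known facts.

**Fact A** (three-lines theorem). For symmetric $E,E'$ and any matrix $M$, every Schatten norm of $e^{sE}Me^{sE'}$ is a log-convex function of $s\in\mathbb R$.

**Fact B** (Lieb–Thirring [LT]). For $W\succeq0$ and any $M$, we have $\operatorname{tr}(MWM^\top)^q\le\operatorname{tr}\big((M^\top M)^qW^q\big)$. The two sides agree to first order at $W=I$.

**Fact C** ([HMT, Corollary 10.9], with target rank and oversampling both $2k$). Let $M$ be within Frobenius distance $a$ of a matrix of rank at most $k$, where $k\ge q$. Let $\Pi$ be the orthogonal projector onto the range of $M^\top\Omega$, where $\Omega$ is Gaussian with $4k$ columns. With probability $1-O(e^{-k})$,
$$\|M(I-\Pi)\|=O(a/\sqrt k).$$

In that event $\|M(I-\Pi)\|_F=O(a)$ as well, because the singular values after the first $k$ have Euclidean norm at most $a$.

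Systems with few outlying eigenvalues are known to be easy to solve; see for example [DY]. We need a version that allows outliers at both ends of the spectrum.

**Lemma 3.** Let $M\succeq I/\mathrm{poly}$ have order at most $N$, with all but $k$ eigenvalues in $[1/c,c]$ for a constant $c$. Suppose $M$ can be applied to $k$ vectors in time $O^*(\mathrm{MM}(N,k))$. Then so can an operator at negligible distance from $M^{-1}$, including the time to construct it.

*Proof.* Put $J=I-M/c$ and take a large odd $p=O(q)$. Then $J^p$ is at negligible distance from a matrix of rank $k$. Fact C gives a factored matrix $\Lambda=J^p\Pi$ of rank $\tilde O(k)$ with $\|J^p-\Lambda\|$ negligible. Since $p$ is odd, $I-J^p\succeq I/\mathrm{poly}$. Hence
$$c^{-1}\Big(\sum_{i<p}J^i\Big)(I-\Lambda)^{-1}=M^{-1}(I-J^p)(I-\Lambda)^{-1}$$
is negligibly far from $M^{-1}$. Apply the left side using the Woodbury identity. ∎

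## 3. A barrier with two leverage inequalities

Let $\rho=n/N$, so that $\rho m\le n$. For positive definite $S,P,R$ of order $n$ and $K$ of order $m$, define
$$\begin{aligned}\mathcal G(S;K,P,R)={}&-\rho\log\det K-\log\det P-\tfrac1n\log\det R\\&+\tfrac1q\Big[\operatorname{tr}\big(R^{-1}\Phi_K(P^{-1})\big)^q+\operatorname{tr}\big(S^{-1}(P+R)\big)^q+\operatorname{tr}\big(2S^{-1}R\big)^q\Big].\end{aligned}$$
We call the last three terms the *penalties*. The barrier is
$$\psi(S)=\min_{K,P,R}\mathcal G(S;K,P,R).$$
At a minimizer, set
$$X=X(S)=\big(S^{-1}(P+R)\big)^qS^{-1}+\big(2S^{-1}R\big)^qS^{-1}.$$

A simultaneous congruence of $S,A_i,P,R$ changes $\mathcal G$ by a constant and transforms $X$ like $S^{-1}$. A change of basis of the $A_i$, with the matching congruence of $K$, also changes $\mathcal G$ by a constant. We use these normalizations freely.

**The minimum is attained.** Take $S=I$ and Frobenius-orthonormal $A_i$, and let $a=\max(1,\|P+R\|)$. The second penalty is at least $(a^q-1)/q$. The first is at least $(\operatorname{tr}K/(na^2))^q/q$. The logarithmic terms are at least $-O(n)\log(a+\operatorname{tr}K)$. So on a sublevel set, $K,P,R$ are bounded above, and then their determinants are bounded below. Quantitatively, $\mathcal G\le\mathrm{poly}$ implies that $\|K\|$, $\|P\|$, $\|R\|$ and $\|\log K\|$ are at most poly.

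**Geodesic convexity.** Move each $Y\in\{S,K,P,R\}$ along a geodesic $Y^{1/2}e^{sE_Y}Y^{1/2}$. The logarithmic terms are affine in $s$. Up to constant factors, the penalties are the $2q$-th powers of the Schatten $2q$-norms of
$$R^{-1/2}[A_1\cdots A_m](K^{1/2}\otimes P^{-1/2}),\qquad S^{-1/2}[P^{1/2}\ \ R^{1/2}],\qquad S^{-1/2}R^{1/2}.$$
Moving along the geodesics amounts to multiplying each of these on both sides by exponentials as in Fact A. So every term of $\mathcal G$ is convex in $s$.

**Proposition 4.** Let $\nu=n+1+2\rho m\le4n$.

(a) $X\succeq S^{-1}$, $\langle X,S\rangle=\nu$, and $0.45S\preceq P\preceq1.1S$.

(b) In the normalization $S=I$, every $\Delta\succ-I$ satisfies
$$\operatorname{tr}X\ell(\Delta)\le\psi(I+\Delta)-\psi(I)+\operatorname{tr}X\Delta\le\operatorname{tr}Xu(\Delta).\tag{4}$$
In particular, $\psi$ is convex with gradient $-X$ and tends to infinity at the boundary of the cone.

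(c) With $J=Q(X,P^{-1})^{-1}$,
$$\Phi_J(P^{-1})\preceq\frac9\rho P,\qquad\Phi_J(X)\preceq\frac{48}\rho PXP.\tag{5}$$

*Proof.* Take $S=I$. Put $M=R^{-1/2}\Phi_K(P^{-1})R^{-1/2}$ and $\Lambda=R^{-1/2}M^{q-1}R^{-1/2}$. Stationarity in $K$, $P$ and $R$ reads
$$\rho K^{-1}=Q(\Lambda,P^{-1}),\tag{6}$$
$$(P+R)^{q-1}=P^{-1}+P^{-1}\Phi_K(\Lambda)P^{-1},\tag{7}$$
$$Y:=(P+R)^{q-1}+2(2R)^{q-1}=\tfrac1nR^{-1}+R^{-1/2}M^qR^{-1/2}.\tag{8}$$

(a) Pairing (6) with $K$ gives $\operatorname{tr}M^q=\rho m$. Pairing (7) with $P$ and (8) with $R$, and adding, gives $\operatorname{tr}X=\nu$. Since $(4n)^{1/q}\le1.1$, each of $M$, $P+R$ and $2R$ is at most $1.1I$. By (7), $(P+R)^{q-1}\succeq P^{-1}\succeq(P+R)^{-1}$, so $P+R\succeq I$. Hence $X\succeq I$ and $P\succeq0.45I$.

(b) Join $(I;K,P,R)$ by a geodesic to $I+\Delta$ and its minimizer. By stationarity, the initial derivative of $\mathcal G$ is $-\operatorname{tr}X\log(I+\Delta)$. Geodesic convexity gives the lower bound. For the upper bound, keep $K,P,R$ fixed and apply Fact B to the last two penalties with $W=(I+\Delta)^{-1}$.

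(c) From the definition of $Y$ we have $X\preceq1.1Y$ and $Y\preceq3X$. Considering $x\le1/2$ and $x>1/2$ separately shows that $x^{q-1}\le2(1/n+x^q)$ for $x\ge0$. So (8) gives
$$\Lambda\preceq2Y\preceq6X,\qquad X\preceq\tfrac{1.1}nR^{-1}+1.21\Lambda.$$
The first inequality and (6) give $J\preceq6K/\rho$. The first claim follows because $\Phi_K(P^{-1})\preceq1.1R\preceq1.4P$.

For the second claim, (7) gives $\Phi_K(\Lambda)\preceq P(P+R)^{q-1}P\preceq PXP$. Also
$$\operatorname{tr}\Phi_K(R^{-1})=\langle R^{-1},\Phi_K(I)\rangle\le1.1\operatorname{tr}M\le1.21n.$$
Since $PXP\succeq P^2\succeq I/5$, we obtain $\Phi_K(X)\preceq1.34I+1.21PXP\preceq8PXP$. ∎

**Lemma 5.** Given $S$, the matrices $P$ and $X$ can be computed with negligible relative error in time $O^*(N^\omega)$.

*Proof.* Take $S=I$ and orthonormal $A_i$. Start from $(K,P,R)=(I/(16N),I/2,I/4)$, where $\mathcal G\le\mathrm{poly}$. We use two kinds of update, each costing $O^*(N^\omega)$ by (2). Define $M$ and $\Lambda$ from the current iterate as above.

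*Updating $K$.* Put $\Theta=K^{1/2}Q(\Lambda,P^{-1})K^{1/2}/\rho$. This matrix is positive definite, because the range of $M$ contains the range of every $R^{-1/2}A_i$. Replace $K$ by $K^{1/2}WK^{1/2}$. By ordinary convexity in $K$ and by Fact B, the change in $\mathcal G$ lies between
$$\rho\big[\operatorname{tr}\Theta(W-I)-\log\det W\big]\quad\text{and}\quad\rho\big[\tfrac1q\operatorname{tr}\Theta(W^q-I)-\log\det W\big].$$
So no $W$ decreases $\mathcal G$ by more than $d_K=\rho\operatorname{tr}(\Theta-I-\log\Theta)$, while $W=\Theta^{-1/q}$ decreases it by at least $d_K/q$. After $\tilde O(1)$ such updates, $d_K$ and hence $\|\Theta-I\|$ are negligible.

*Updating $Y\in\{P,R\}$.* Replace $Y$ by $Y^{1/2}WY^{1/2}$. At $W=I$, let $-T_-$ be the gradient in $W$ of the logarithmic terms plus the first penalty. Let $T_+$ be the gradient of the other two penalties. Both matrices are positive definite. By Fact B and $-\log w\le(w^{-q}-1)/q$, the change in $\mathcal G$ is at most
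$$\tfrac1q\big[\operatorname{tr}T_-(W^{-q}-I)+\operatorname{tr}T_+(W^q-I)\big].$$
Take $W^q=V$, where $V\succ0$ solves $VT_+V=T_-$. The bound then equals $-d_Y/q$, where $d_Y=\operatorname{tr}T_+(V-I)^2$.

*The algorithm.* In each round, first optimize $K$. Then update whichever of $P,R$ has the larger $d_Y$. Finally add $\delta I$ to both $P$ and $R$, for a negligible $\delta$. The last operation raises $\mathcal G$ by at most $\delta\cdot\mathrm{poly}$.

*Convergence.* Let $(K^*,P^*,R^*)$ be a minimizer and $E_Y=\log(Y^{-1/2}Y^*Y^{-1/2})$. By (8), $R^*\succeq I/(12n^2)$. The iterates satisfy $\delta I\preceq P,R\preceq\mathrm{poly}\cdot I$. Hence $\|E_P\|,\|E_R\|\le a$ for some $a=O(q)$, and $\|E_K\|\le\mathrm{poly}$.

Use geodesic convexity for the logarithmic terms and the first penalty, and ordinary convexity for the other two. This gives
$$\mathcal G-\psi(I)\le\rho\operatorname{tr}(I-\Theta)E_K+\sum_{Y\in\{P,R\}}\big[\operatorname{tr}T_-E_Y-\operatorname{tr}T_+(e^{E_Y}-I)\big].\tag{9}$$
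The first term is negligible once $K$ has been optimized. Expanding $T_-=VT_+V$ around $V=I$ gives
$$\operatorname{tr}(T_--T_+)E_Y\le2\sqrt{d_Y\operatorname{tr}T_+E_Y^2}+a\,d_Y.$$
Also $e^x-1-x\ge x^2/(2+a)$ for $x\ge-a$. So each bracket in (9) is at most $(2a+2)d_Y$. Each round therefore removes an $\Omega(q^{-2})$ fraction of the gap, up to a negligible term, and $\tilde O(1)$ rounds make the gap negligible.

Finally, apply (9) with the roles of the iterate and the minimizer exchanged. At the minimizer, $\Theta=I$ and $T_+=T_-\succeq I/n$. So the gap is at least $\frac1n\sum_{Y\in\{P,R\}}\operatorname{tr}(e^{-E_Y}-I+E_Y)$. Thus $P$ and $R$, and hence $X$, have negligible relative error. ∎

## 4. Minimizing the local model with one factorization

Let $I\preceq T\preceq\mathrm{poly}\cdot I$ and $\kappa\ge1$. Let $B_1,\dots,B_m$ have the form (1) and satisfy
$$\operatorname{tr}B_iTB_j=\delta_{ij},\qquad\sum_iB_i^2\preceq\kappa I,\qquad\sum_iB_iTB_i\preceq\kappa T.\tag{10}$$
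In this section $Q$, $U$ and $D$ refer to the $B_i$. Write $B(h)=\sum_ih_iB_i$ and define
$$\phi(h)=\operatorname{tr}T\gamma_1(\Delta)+\operatorname{tr}\ell(\Delta)+\operatorname{tr}u(\Delta),\qquad\Delta=B(h).$$
Let $\phi^*$ be its convex conjugate. The term $\ell$ provides self-concordance, and the term $u$ keeps $I+\Delta$ away from singularity.

**Proposition 6.** Suppose $\phi^*(g)\le G$, where $1\le G\le2^{q-2}$. Let $1/\mathrm{poly}\le\eta<1$ and $\zeta\ge q^{-O(1)}$. In time $O^*(N^\omega+\sqrt G\,\mathrm{MM}(N,\kappa G))$ one can find $h$ with
$$(1-\eta)\langle g,h\rangle-\phi(h)\ge\phi^*((1-\eta)g)-\zeta.$$

*Proof.* Precompute $T^{1/2}$, $U^\top U$ and $U^\top TU$. At a point $h$, define the matrices
$$Z=I+\Delta,\quad W=Z^{-1},\quad\sigma=I-W,\quad\gamma=\gamma_1(\Delta)=\Delta-\sigma,\quad f=W+W^{q+1}-2I.$$
The algorithm only applies these to thin blocks of vectors.

**Step 1: derivatives.** Put $Y=WTW+W+W^{q+1}$ and $H=Q(Y,W)$. Then $\partial_i\phi=\langle B_i,T+2I-Y\rangle$. For a direction $v$, let $B=B(v)$ and $\hat B=W^{1/2}BW^{1/2}$. We have
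$$v^\top\nabla^2\phi\,v=2\operatorname{tr}(W^{1/2}TW^{1/2}\hat B^2)+\operatorname{tr}\hat B^2+\sum_{j=0}^q\operatorname{tr}(W^j\hat BW^{q-j}\hat B).$$
By weighted AM–GM in an eigenbasis of $W$, each term of the last sum lies between $0$ and $\operatorname{tr}W^q\hat B^2$. Hence
$$H\preceq\nabla^2\phi\preceq(q+1)H,\qquad\|\hat B\|_F^2\le v^\top Hv.$$

The third derivative consists of $-6\operatorname{tr}(W^{1/2}TW^{1/2}\hat B^3)$, $-2\operatorname{tr}\hat B^3$, and $O(q^2)$ terms $-\operatorname{tr}(W^a\hat BW^b\hat BW^c\hat B)$ with $a+b+c=q$. The inequality $w_i^aw_j^bw_k^c\le w_i^q+w_j^q+w_k^q$ bounds each of the latter in absolute value by $3\|\hat B\|_F\operatorname{tr}W^q\hat B^2$. So the third derivative is $O(q^2)(v^\top Hv)^{3/2}$, and a multiple $q^{O(1)}\phi$ is standard self-concordant. Write $\|\cdot\|_h$ and $\|\cdot\|_h^*$ for the local norm of $\phi$ and its dual.

**Step 2: a short path.** We follow the path $\nabla\phi(h_t)=tg$ from $h_0=0$ to $t=1-\eta$. The point $h_t$ exists because $\phi-t\langle g,\cdot\rangle\ge(1-t)\phi-G$ is coercive.

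The function $p(t)=\phi^*(tg)$ is convex and increasing, with $0\le p\le G$ on $[0,1]$. So $p'(1-a)\le G/a$. Also $p''(t)=\|\dot h_t\|_{h_t}^2$. By Cauchy–Schwarz, the length of the path over $[1-2a,1-a]$ is at most $\sqrt{a\,p'(1-a)}\le\sqrt G$. Summing over dyadic $a\ge\eta$ bounds the total length by $\tilde O(\sqrt G)$.

We use the standard short-step scheme [NN]. It maintains
$$\|\nabla\phi(h)-tg\|_h^*\le\zeta'\tag{11}$$
at all iterates, for a sufficiently small $\zeta'=q^{-O(1)}$. It alternates two operations:

- increase $t$ by $q^{-O(1)}/\|g\|_h^*$;
- take $\tilde O(1)$ gradient steps preconditioned by a constant-factor spectral approximation $\bar H$ of $H$.

Near the path the Hessian varies by at most a constant factor between consecutive points. The second operation is therefore gradient descent with condition number $O(q)$, and it tolerates gradient errors of dual norm $q^{-O(1)}$. Each increase of $t$ covers path length $q^{-O(1)}$, so there are $\tilde O(\sqrt G)$ steps in total. At $t=1-\eta$, (11) gives the required accuracy.

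It remains to apply $\bar H^{-1}$ and to estimate $\nabla\phi$, at any point satisfying (11), in time $O^*(\mathrm{MM}(N,\kappa G))$.

**Step 3: structure of the iterates.** Let $e=\langle\nabla\phi(h),h\rangle-\phi(h)$. By (11), $e\le G+\zeta'\|h\|_h$. With $w=1/(1+x)$ we have $x\gamma_1'-\gamma_1=(1-w)^2$ and $x\ell'-\ell\ge0$. Also
$$xu'-u=(w-1)\Big(w^q-\frac1q\sum_{j=0}^{q-1}w^j\Big)\ge(1-w)^2w^{q-1}.$$
Thus $e\ge\operatorname{tr}T\sigma^2+\operatorname{tr}\sigma^2W^{q-1}$, and so $\|W\|\le\max(2,e^{1/(q-1)})$. It follows that
$$\|h\|_h^2=2\operatorname{tr}T\sigma^2W+\operatorname{tr}\sigma^2+(q+1)\operatorname{tr}\sigma^2W^q=O(q)(1+e)^2.$$
For small $\zeta'$ this forces $e\le2G$. Therefore
$$\operatorname{tr}T\sigma^2+\operatorname{tr}\sigma^2W^{q-1}\le2G,\qquad W\preceq2I.\tag{12}$$
Moreover, $\phi(h)-t\langle g,h\rangle\le1$ gives $\eta\phi(h)\le G+1$. Hence $Z\preceq\mathrm{poly}\cdot I$ and $H\succeq I/\mathrm{poly}$.

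By (12), only $\tilde O(G)$ eigenvalues of $\Delta$ lie outside $[-1/q,1/q]$. We can apply $\Delta=U\operatorname{Diag}(Dh)U^\top$ to $\tilde O(\kappa G)$ vectors within the time budget. By Lemma 3 we can also apply $W$, and hence $\sigma$, $\gamma$ and $f$, with negligible error. All these matrices have norm at most poly, so we ignore that error.

**Step 4: $H$ has few outlying eigenvalues.** We have $WTW\preceq2T+2\sigma T\sigma$. Considering $w\le1+1/q$ and $w>1+1/q$ separately gives $W^{q+1}\preceq4I+4q^2\sigma^2W^{q-1}$. By (12), $Y\preceq8T+E$ for some $E\succeq0$ with $\operatorname{tr}E=\tilde O(G)$. Hence
$$H\preceq16I+2Q(E,I),\qquad\operatorname{tr}Q(E,I)=\operatorname{tr}\Big(E\sum_iB_i^2\Big)=\tilde O(\kappa G).$$

For the lower bound, write $B=WBW+\sigma BW+B\sigma$. Since $W\preceq2I$,
$$|v|^2=\|T^{1/2}B\|_F^2\le6\,v^\top Hv+12\|T^{1/2}\sigma B\|_F^2+3\|T^{1/2}B\sigma\|_F^2.$$
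As quadratic forms in $v$, the last two squared norms have traces
$$\operatorname{tr}\Big(\sigma T\sigma\sum_iB_i^2\Big)\quad\text{and}\quad\operatorname{tr}\Big(\sigma^2\sum_iB_iTB_i\Big).$$
By the two inequalities in (10), each is at most $\kappa\operatorname{tr}T\sigma^2\le2\kappa G$. So all but $\tilde O(\kappa G)$ eigenvalues of $H$ lie in $[1/12,17]$.

**Step 5: deflation.** Consider the five matrices
$$\Delta,\qquad\Delta T^{1/2},\qquad\Delta^2T^{1/2},\qquad Zf,\qquad T^{1/2}\gamma T^{1/2}.$$
Each is within squared Frobenius distance $\tilde O(G)$ of a matrix of rank $\tilde O(G)$. To see this, remove the $\tilde O(G)$ eigenvalues of $\Delta$ outside $[-1/q,1/q]$. On the remaining spectrum, $|\Delta|$, $\Delta^2$ and $|Zf|$ are $O(q)|\sigma|$, so (12) handles the first four matrices. What remains of the fifth is positive semidefinite with trace $O(G)$. Removing its $\lceil G\rceil$ largest eigenvalues leaves squared Frobenius norm $O(G)$.

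Apply Fact C to the five matrices stacked vertically, with $k=\tilde O(G)$ large enough. (If $4k\ge n$, take $\Pi=I$.) We obtain a projector $\Pi$ of rank $\tilde O(G)$. With $\Pi'=I-\Pi$, each of the five matrices $M$ satisfies $\|M\Pi'\|\le1/10$ and $\|M\Pi'\|_F^2=\tilde O(G)$.

Put $V=T^{1/2}\Pi'$. Since $Z\sigma=\Delta$, $Z\gamma=\Delta^2$ and $Z\succeq I/2$, each $M\in\{\sigma V,\gamma V,f\Pi'\}$ satisfies
$$\|M\|\le0.2,\qquad\|Z^{1/2}M\|^2\le0.02,\qquad\|M\|_F^2=\tilde O(G).\tag{13}$$
In addition,
$$\|Z^{1/2}\Pi'\|^2\le1.1,\qquad\|T^{1/2}\gamma V\|_F^2=\tilde O(G).\tag{14}$$

**Step 6: Newton systems.** Define
$$\bar W=(Z-\Pi'\Delta\Pi')^{-1},\qquad\bar Y=WT^{1/2}\Pi T^{1/2}W+VV^\top+2I+f-\Pi'f\Pi'.$$
Since $\|\Pi'\Delta\Pi'\|\le0.1$ and $Z\succeq I/2$, the matrix $\bar W$ is within a constant factor of $W$.

Compare $\bar Y$ with
$$Y=WT^{1/2}\Pi T^{1/2}W+(V-\sigma V)(V-\sigma V)^\top+2I+f.$$
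We have $2I+f\succeq W$. By (13) and (14), $\sigma VV^\top\sigma\preceq0.02W$ and $\pm\Pi'f\Pi'\preceq0.22W$. So $\bar Y$ is within a constant factor of $Y$. Consequently $\bar H=Q(\bar Y,\bar W)$ is within a constant factor of $H$.

Both $\bar W-I$ and $\bar Y-T-2I$ have rank $\tilde O(G)$, and their factors are obtained from thin products. So $U^\top\bar WU$ and $U^\top\bar YU$ can be formed from the precomputed matrices in time $O^*(\mathrm{MM}(N,G))$. Their Hadamard product costs $N^2$ more. By (2), we can now apply $\bar H$ to $\tilde O(\kappa G)$ vectors within the budget. By Step 4 and Lemma 3, we can apply $\bar H^{-1}$.

**Step 7: the gradient.** Substituting $W=I-\sigma$ and $\sigma=\Delta-\gamma$ gives
$$WBW=B-B\Delta-\Delta B+\sigma B\sigma+B\gamma+\gamma B.$$
Since $\operatorname{tr}TB_i\Delta=h_i$, we obtain
$$\partial_i\phi=2h_i-\operatorname{tr}\mathcal R(B_i),\qquad\mathcal R(B)=T^{1/2}(\sigma B\sigma+2B\gamma)T^{1/2}+Bf.$$
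Compute $\operatorname{tr}\Pi\mathcal R(B_i)\Pi$ directly, using an orthonormal basis of the range of $\Pi$. Estimate the rest by averaging $z^\top\Pi'\mathcal R(B_i)\Pi'z$ over $r$ standard Gaussian vectors $z$, using the same vectors for all $i$.

Each basis vector or probe contributes three expressions of the form $(a^\top B_ia')_i=D^\top\big((U^\top a)\circ(U^\top a')\big)$. So for $r=\tilde O(\kappa G)$ the whole estimate fits within the budget.

The estimate is unbiased. Let $\Sigma$ be the covariance matrix of one probe. For $B=B(v)$,
$$v^\top\Sigma v\le2\big\|(\sigma V)^\top B\,\sigma V+2V^\top B\,\gamma V+\Pi'B\,f\Pi'\big\|_F^2.$$
We bound this in two ways.

First, sum over the coordinate vectors $v$. By (10), (13) and (14),
$$\operatorname{tr}\Sigma=O(\kappa)\big(\|\sigma V\|_F^2+\|T^{1/2}\gamma V\|_F^2+\|f\Pi'\|_F^2\big)=\tilde O(\kappa G).$$
The middle term uses $\sum_iB_iVV^\top B_i\preceq\sum_iB_iTB_i\preceq\kappa T$.

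Second, write $B=Z^{1/2}\hat BZ^{1/2}$. By (13) and (14), the first and third terms have Frobenius norm $O(\|\hat B\|_F)$. In the middle term, substitute $V=WV+\sigma V$ on the left. Its Frobenius norm is then $O(\|T^{1/2}WBW^{1/2}\|_F+\|\hat B\|_F)$. Both of these squared norms are at most $v^\top Hv$. Hence $\Sigma\preceq O(1)H$.

Now evaluate $\operatorname{tr}H^{-1}\Sigma$ in an eigenbasis of $H$. By the second bound, each of the $\tilde O(\kappa G)$ eigenvalues below $1/12$ contributes $O(1)$. The other eigenvalues contribute at most $12\operatorname{tr}\Sigma$ in total. So
$$\operatorname{tr}H^{-1}\Sigma=\tilde O(\kappa G).$$
The squared error in the $H^{-1}$ norm therefore has mean $\tilde O(\kappa G)/r$. It is a nonnegative polynomial of degree four in Gaussian variables. By Gaussian hypercontractivity, it exceeds $O(q^2)$ times its mean with probability at most $e^{-q}$. Thus $r=\tilde O(\kappa G)$ probes give the accuracy required in Step 2. ∎

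## 5. Following the central path

Let $S(y)=C-\sum_iy_iA_i$, and suppose $\{y:S(y)\succ0\}$ is nonempty and bounded. For an affine function $c$, let
$$F_t(y)=t\,c(y)+\psi(S(y)).$$
Let $y_t$ be its minimizer, $S_t=S(y_t)$, and $\mathrm{gap}_t(y)=F_t(y)-F_t(y_t)$. Fix $\zeta=q^{-7}$, and put
$$\mathcal T=N^\omega+L\cdot\mathrm{MM}(N,L^2N/n).$$

**Lemma 7.** Suppose $\mathrm{gap}_t(y)=O(L^2)$, and $S(y)$ and $S_t$ are within a factor poly of each other. In time $O^*(\mathcal T)$ one can find $y'$ with
$$\mathrm{gap}_t(y')\le\big(1-\Omega(q^{-4})\big)\,\mathrm{gap}_t(y)+\zeta.$$

*Proof.* Compute $P$ and $X$ at $S=S(y)$ by Lemma 5, and apply a congruence that makes $P=I/7$. By Proposition 4(a), $I/8\preceq S\preceq I/3$, $X\succeq3I$ and $\operatorname{tr}X\le8\nu$. Put $T=X-2I$, so that $T\succeq X/3\succeq I$.

Choose coordinates in which $S(y+h)=S+B(h)$ and $\operatorname{tr}B_iTB_j=\delta_{ij}$. Since $Q(T,I)\succeq Q(X,P^{-1})/21$, the inequalities (5) give (10) with $\kappa=O(N/n)$.

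Let $g=-\nabla F_t(y)$, and let $\mathcal D(h)=F_t(y+h)-F_t(y)+\langle g,h\rangle$. For $h^*=y_t-y$, convexity of $\psi$ and Proposition 4(a) give
$$\mathcal D(h^*)\le\langle X-X(S_t),S_t-S\rangle\le\langle X,S_t\rangle+\langle X(S_t),S\rangle\le\mathrm{poly}.$$
Choose $\eta=1/\mathrm{poly}$ with $\eta\le1/10$ and $4\eta\mathcal D(h^*)\le\zeta$. Put $\beta=1-\eta$, and let $\lambda=O(q)$ be as in (3).

To compare $\mathcal D$ with the model $\phi$, define
$$\Gamma_M(\Delta)=\operatorname{tr}X\Delta(M+\Delta)^{-1}\Delta,$$
with value $+\infty$ unless $M+\Delta\succ0$. This expression is invariant under our congruences and decreasing in $M$. It satisfies $\Gamma_{\theta M}(\theta\Delta)=\theta\Gamma_M(\Delta)$ and $\Gamma_{\lambda I}(\Delta)=\operatorname{tr}X\gamma_\lambda(\Delta)$.

By (3) and (4), $\mathcal D$ lies between $\beta\Gamma_{\lambda S}$ and $\Gamma_{S/q}$. By (3), $\phi$ lies between $\beta\Gamma_{\lambda I}$ and $\Gamma_{I/q}$. So both lie between $\beta\Gamma_{\lambda I}$ and $\Gamma_{I/(8q)}$. With $\theta=1/(8q\lambda)$, it follows that for all $h$,
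$$\beta\,\mathcal D(\theta h)\le\theta\,\phi(h),\qquad\beta\,\phi(\theta h)\le\theta\,\mathcal D(h).\tag{15}$$

The first inequality in (15) gives
$$F_t(y)-F_t(y+\theta h)\ge\frac\theta\beta\big[\beta\langle g,h\rangle-\phi(h)\big]\ge\frac{\theta}{\beta^{2}}\big[\beta^2\langle g,h\rangle-\phi(h)\big].\tag{16}$$
In particular, $\phi^*(\beta g)\le\mathrm{gap}_t(y)/\theta=\tilde O(L^2)$. Since $\langle g,h^*\rangle=\mathrm{gap}_t(y)+\mathcal D(h^*)$, the second inequality in (15) gives
$$\phi^*(\beta^2g)\ge\theta\big[\beta^2\langle g,h^*\rangle-\mathcal D(h^*)/\beta\big]\ge\tfrac\theta2\,\mathrm{gap}_t(y)-\zeta.$$

Apply Proposition 6 to $\beta g$ with $G=\tilde O(L^2)$, and set $y'=y+\theta h$. By (16), $F_t$ decreases by at least $\frac{\theta^2}2\mathrm{gap}_t(y)-\zeta$.

It remains to account for the relative error $\delta$ from Lemma 5. It preserves (10) up to constants, multiplies $\phi$ by $1\pm\delta\cdot\mathrm{poly}$, and changes $\langle g,h\rangle$ by at most $\delta\cdot\mathrm{poly}\cdot(1+\phi(h))$. For negligible $\delta$, these changes are absorbed into $\eta$ and $\zeta$. ∎

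**Lemma 8.** Suppose $\mathrm{gap}_t(y^0)\le3$ and $|\log(t'/t)|\le L/(4\sqrt n)$. In time $O^*(\mathcal T)$ one can find $y$ with $\mathrm{gap}_{t'}(y)\le1/(10q)$.

*Proof.* Normalize $S_t=I$, let $X=X(S_t)$, and write $S(y)=I+\Delta$. Optimality of $y_t$ and (4) give
$$t\big(c(y)-c(y_t)\big)=\operatorname{tr}X\Delta,\qquad\mathrm{gap}_t(y)\ge\operatorname{tr}X\ell(\Delta)\ge\operatorname{tr}\ell(\Delta).$$
The second relation implies
$$e^{-1-\mathrm{gap}_t(y)}S_t\preceq S(y)\preceq\big(2+2\,\mathrm{gap}_t(y)\big)S_t.\tag{17}$$

Let $\delta=L/(2\sqrt n)$, so that $|t'/t-1|\le\delta\le1/2$. Maximizing over $x$ shows that $\delta|x|\le\ell(x)+\delta^2$. Since $\delta^2\nu\le L^2$,
$$\big|(t'-t)\big(c(y)-c(y_t)\big)\big|\le\mathrm{gap}_t(y)+L^2.$$
So $F_{t'}(y)-F_{t'}(y_t)$ lies in $[-L^2,\ 2\,\mathrm{gap}_t(y)+L^2]$ for every $y$. Hence
$$\mathrm{gap}_{t'}(y)\le2\,\mathrm{gap}_t(y)+2L^2.$$
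The same holds with $t$ and $t'$ exchanged. In particular, $\mathrm{gap}_{t'}(y^0)$ and $\mathrm{gap}_t(y_{t'})$ are $O(L^2)$. By (17), $S_{t'}\preceq O(L^2)S(y^0)$.

Starting from $y^0$, repeatedly apply Lemma 7 with parameter $t'$, and replace its output $y'$ by
$$(1-\zeta/L^2)\,y'+(\zeta/L^2)\,y^0.$$
By convexity, this averaging adds $O(\zeta)$ to the gap, so the gap remains $O(L^2)$. The averaging also ensures $S(y)\succeq(\zeta/L^2)S(y^0)\succeq S_{t'}/\mathrm{poly}$, while (17) gives $S(y)\preceq O(L^2)S_{t'}$. So the hypotheses of Lemma 7 hold throughout. After $\tilde O(1)$ rounds, the gap is $O(q^4\zeta)\le1/(10q)$. ∎

## 6. Proof of Theorem 1

**Normalization.** Scale so that $\tau=1$ and $\|C\|\le1$. Add a slack diagonal entry to $X$, add the constraint $\operatorname{tr}X=1$, and replace $C$ by $C+2I$. This shifts the optimum by $2$. Now $I\preceq C\preceq3I$, and there is an optimal $X^*$ of trace $1$.

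Put $\mu=3n+4n/\varepsilon$. We apply Sections 3–5 to
$$\bar S(y)=\operatorname{diag}\big(S(y),\ \mu-\operatorname{tr}S(y)\big),$$
whose constraint matrices are $\bar A_i=\operatorname{diag}(A_i,-\operatorname{tr}A_i)$. These changes increase $n$ and $N$ by at most constant factors. The feasible region is bounded because $\operatorname{tr}\bar S(y)=\mu$, and $\bar S(0)\succeq I$.

**Path following.** Let $X_0=X(\bar S(0))$ and $c_0(y)=\langle X_0,\bar S(y)\rangle$. Then $y=0$ minimizes $c_0(y)+\psi(\bar S(y))$. Since $\operatorname{tr}X_0\le\nu$, the function $c_0$ varies by at most $\nu\mu$ on the feasible region. The true objective
$$c_1(y)=-b^\top y=\langle X^*,S(y)\rangle-\mathrm{OPT}$$
varies by at most $\mu$.

Use Lemma 8 with $c=c_0$ to decrease $t$ from $1$ to $1/(\nu\mu)$. At that point both $tc_0$ and $tc_1$ vary by at most $1$. So the current point has gap at most $3$ for $c=c_1$. Switch to $c_1$, and increase $t$ to $2\nu/\varepsilon$.

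This takes $O\big((\sqrt n/L)\log(N/\varepsilon)\big)$ applications of Lemma 8, each costing $O^*(\mathcal T)$. That is the claimed running time.

**Recovering a primal solution.** At the final point, normalize $\bar S(y)=I$ and write $Y=X(\bar S(y))\succeq I$. The gradient of $F_t$ has entries $r_i=\langle\bar A_i,Y\rangle-tb_i$. Put
$$h=Q(Y,I)^{-1}r,\qquad E=\sum_ih_i\bar A_i,\qquad d^2=\langle r,h\rangle=\operatorname{tr}YE^2.$$
Then $\|E\|\le d$. If $d\ge1$, then by (3) and (4) the step $-h/(4qd)$ would decrease $F_t$ by at least $\frac1{4q}-\frac1{12q}$. This exceeds the gap, so $d<1$. Therefore
$$Y'=Y-\tfrac12(YE+EY)=(I-E/2)Y(I-E/2)-\tfrac14EYE\succeq\tfrac14I-\tfrac14I=0.$$
By construction $\langle\bar A_i,Y'\rangle=tb_i$. Also $\langle Y',\bar S(y)\rangle\le\nu+d\sqrt\nu\le2\nu$.

Undo the congruence. Let $X$ be the leading block of $Y'/t$, and let $x\ge0$ be its last diagonal entry. Then
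$$\langle A_i,X\rangle-x\operatorname{tr}A_i=b_i,\qquad\langle C,X\rangle+x(\mu-\operatorname{tr}C)\le b^\top y+\varepsilon\le\mathrm{OPT}+\varepsilon\le4.$$
So $\langle C,X\rangle\le\mathrm{OPT}+\varepsilon$ and $x\le\varepsilon/n$. Hence $|\langle A_i,X\rangle-b_i|\le\varepsilon\|A_i\|$. Finally, $\operatorname{tr}X=1+nx\ge1$, so removing the shift $2I$ preserves the objective bound. Delete the slack row and column, and undo the scaling. ∎

The bound $N^{2.5}$ equals the cost of $\sqrt N$ successive dense matrix–vector products. Whether these SDPs can be solved in the current matrix multiplication time, as linear programs can, remains open.
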